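\documentclass[11pt]{article}

\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Homogenization of random conductances on Sierpinski carpets and their fractional Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

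\begin{abstract}
We prove that random walks among i.i.d.\ conductances on the graphs approximating a generalized Sierpinski carpet homogenize to the Brownian motion of the carpet, and that the associated discrete fractional Gaussian fields converge to their continuous counterparts.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K\subset\R^d$, $d\ge2$, be a generalized Sierpinski carpet, with Laplacian $\Delta$, Hausdorff dimension $d_h$ and walk dimension $d_w$. Let $V_m$ be the graph of the cubes of side $\ell^{-m}$ that remain after $m$ steps of the construction of $K$. We put i.i.d.\ conductances $\omega_{xy}>0$ on its edges and consider the random operator
\begin{equation}\label{intro}
\Delta_m f(x)=\ell^{md_w}\sum_{y\sim x}\omega_{xy}\,(f(y)-f(x)).
\end{equation}
Our first aim is to solve the stochastic homogenization problem for these operators. We prove that on every carpet, recurrent or transient, the whole sequence $\Delta_m$ converges to $a\Delta$ for a deterministic constant $a\in(0,\infty)$. The sense of the convergence depends on the law of the conductances:

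\begin{itemize}
\item If they are bounded away from $0$ and $\infty$, then in almost every environment the heat kernels converge uniformly and the random walks converge to the Brownian motion of $K$ run at speed $a$ (Theorem \ref{thm:main});
\item If $\omega_{xy}$ and $1/\omega_{xy}$ merely have finite means, then the semigroups and the resolvents converge strongly in $L^2$, in probability (Theorem \ref{thm:moments}).
\end{itemize}

Our second aim concerns the fractional Gaussian fields $X^m_s=(1-\Delta_m)^{-s}W$, where $W$ is a white noise. We show that they converge to $X_s=(1-a\Delta)^{-s}W$ in a negative Sobolev space for all $s\ge0$. In the first case above the convergence is uniform when $s>\frac{d_h}{2d_w}$ (Theorem \ref{thm:fields}).

\medskip

On $\Z^d$, homogenization rests on translation invariance and on the corrector; see the survey \cite{Biskup}. On finitely ramified fractals such as the gasket it was obtained by Kumagai and Kusuoka \cite{KK} and extended in \cite{Kumagai,CHK}, by means of a renormalization map acting on a finite dimensional cone of forms. A carpet has no translation group and no such finite dimensional map. The stability theory of Barlow and Bass \cite{BB04} gives heat kernel bounds for \eqref{intro} in the first case above, but no limit. The convergence results that we know of on carpets are all deterministic. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved the uniqueness of the Brownian motion, and Cao and Chen \cite{CC} proved that the renormalized resistances of the approximating Euclidean domains converge. Anisotropic diffusions on pre-carpets are studied in \cite{BHHW} and in the recent work of Cao, Chen and Qiu \cite{CCQ}. To our knowledge, the problem with random conductances was open for every carpet, including the standard planar one.

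\medskip

Our treatment of the fields follows the work of Baudoin and Chen \cite{BC} on the gasket, which builds on \cite{BL,CvG}. There the covariance of a fractional field is written as a time integral of the heat semigroup. H\"older estimates are moved along this representation, and convergence of the semigroups is turned into convergence of the fields. On the gasket the convergence of the semigroups comes from the pointwise definition of the Laplacian. Here it is the unknown, so we prove it first. A bound on the current through an edge, analogous to \cite[Lemma 2.1]{BC}, shows that the covariance of the field with $s=1/2$ hardly depends on any single edge. This covariance is therefore self-averaging, and so is the heat kernel. The uniqueness theorem of \cite{BBKT} then identifies every limit point with a multiple of $\Delta$. Finally, a comparison of semigroups at a mesoscopic time shows that all limit points are equal. This last step replaces the subadditive argument of the Euclidean theory \cite{DM} and needs no matching of boundary values. Variance bounds obtained by resampling one edge are standard on $\Z^d$, see \cite{GO} and its references, and so is the use of equicontinuity in local limit theorems \cite{BH}.

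We do not treat conductances that vanish with positive probability, and we obtain no rate for the convergence of the averaged heat kernel.

\medskip

Section 2 introduces the operators and the fields, and states the results that we take from the literature. Section 3 contains the H\"older estimates and the self-averaging property. The convergence of the heat kernels is proved in Section 4. Section 5 removes the boundedness assumption and treats the fields.

\section{Discrete and continuous FGFs on Sierpinski carpets}

\subsection{The carpet and its Laplacian}

Fix integers $d\ge2$ and $\ell\ge3$. A cube of level $k$ is a set $\ell^{-k}(z+[0,1]^d)$ with $z\in\Z^d$. Choose $N<\ell^d$ cubes of level $1$ in $[0,1]^d$. We assume that their union satisfies the conditions of \cite[Section 2]{BBKT}: it is invariant under the isometries of $[0,1]^d$, has connected interior, satisfies the non-diagonality condition, and contains the edges of $[0,1]^d$. Iterating this choice gives a set $V_k$ of $N^k$ cubes of level $k$, and
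\[
K=\bigcap_{k\ge0}\bigcup_{Q\in V_k}Q .
\]
The standard carpet has $d=2$, $\ell=3$ and $N=8$.

For $Q\in V_k$, let $F_Q$ be the homothety of ratio $\ell^{-k}$ which maps $[0,1]^d$ onto $Q$. The set $K\cap Q=F_Q(K)$ is called a cell of level $k$. Let $\mu$ be the probability measure giving mass $N^{-k}$ to each such cell. It is Ahlfors regular of dimension $d_h=\ln N/\ln\ell$. The set $K^\circ$ of points of $K$ which lie on the boundary of no cube has full measure and is dense. We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(K,\mu)$.

For a cell $S$ of level $k$, let $\varphi_S:K\to S$ be the folding map obtained by successive reflections in the hyperplanes $\{x_i\in\ell^{-k}\Z\}$. It maps each cell of level $k$ isometrically onto $S$. Given a Dirichlet form $(\Q,\D)$ on $L^2(K,\mu)$, put
\[
\D^S=\{g:S\to\R \ :\ g\circ\varphi_S\in\D\},\qquad \Q^S(g)=N^{-k}\Q(g\circ\varphi_S).
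\]

\begin{defn}[\cite{BBKT}]\label{def:inv}
The form $(\Q,\D)$ is invariant if the following holds for all $k\ge0$.
\begin{enumerate}
\item[(a)] If $f\in\D$, then $f|_S\in\D^S$ for every cell $S$ of level $k$, and $\Q(f)=\sum_S\Q^S(f|_S)$.
\item[(b)] If an isometry $\Psi$ of $\R^d$ maps a cell $S$ of level $k$ onto a cell $S'$ of level $k$, and $g\in\D^{S'}$, then $g\circ\Psi\in\D^S$ and $\Q^S(g\circ\Psi)=\Q^{S'}(g)$.
\end{enumerate}
\end{defn}

The next theorem gathers what we need about $K$. The uniqueness statement and item 1 are from \cite{BBKT}. Item 2 is a weak form of the sub-Gaussian estimates of \cite{BB99,BBKT}, and item 3 is due to Hino \cite[Sections 4 and 5]{Hino}.

\begin{thm}\label{thm:known}
Up to a positive factor, there is exactly one nonzero, local, regular, conservative and invariant Dirichlet form $(\E,\F)$ on $L^2(K,\mu)$. There is a number $d_w\ge2$ such that, with
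\[
\tau=\ell^{d_w},\qquad \rho=\tau/N,\qquad \gamma=d_h/d_w,
\]
the following properties hold.
\begin{enumerate}
\item For $f\in\F$ and $k\ge 0$, $\E(f)=\rho^k\sum_{Q\in V_k}\E(f\circ F_Q)$.
\item The form has a continuous heat kernel, and for $0<t\le1$
\begin{align}
p_t(x,y)&\le Ct^{-\gamma}\exp\big(-c|x-y|/t^{1/d_w}\big),\label{upper}\\
p_t(x,y)&\ge ct^{-\gamma}\qquad\text{if } |x-y|\le d\, t^{1/d_w}.\label{lower}
\end{align}
\item The energy measure of any $f\in\F$ gives no mass to the boundary of any cube $Q\in V_k$, $k\ge0$.
\end{enumerate}
\end{thm}

We fix the factor once and for all. Let $\Delta$ be the generator of $\E$, $P_t$ its semigroup and $(B_t)$ its diffusion, the Brownian motion of $K$. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta$, with orthonormal eigenfunctions $\Phi_j$. Integrating \eqref{upper} on the diagonal shows that
\begin{equation}\label{trace}
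\sum_{j\ge0}(1+\lambda_j)^{-\alpha}<\infty\qquad\text{for }\alpha>\gamma .
\end{equation}

\subsection{Discrete Laplacians with random conductances}

Two cubes of $V_m$ are neighbors if they share a face of dimension $d-1$. Distances to cubes are measured from their centers. The dilated graphs $\ell^mV_m$ increase to an infinite graph $V_\infty$. On its edges we are given i.i.d.\ positive random variables $\omega_e$, with expectation denoted by $\EE$, and we transfer them to the edges of $V_m$. We consider two assumptions:
\begin{align}
&\Lambda^{-1}\le\omega_e\le\Lambda\quad\text{for some constant }\Lambda;\tag{A}\label{A}\\
&\EE[\omega_e]+\EE[\omega_e^{-1}]<\infty.\tag{B}\label{B}
\end{align}
\emph{Assumption \eqref{A} is in force until the end of Section 4.} Unless stated otherwise, the constants $c,C$ depend only on $K$ and $\Lambda$.

Functions on $V_m$ are identified with functions on $K^\circ$ which are constant in each cube of $V_m$, and $\Pi_m$ is the orthogonal projection of $L^2(K,\mu)$ onto them. Orient the edges arbitrarily and write $\nabla_ef$ for the increment of $f$ along $e$. The operator \eqref{intro} is symmetric, and its form is
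\[
\E_m(f)=-\langle f,\Delta_mf\rangle=\rho^m\sum_e\omega_e(\nabla_ef)^2 .
\]
A function $g(-\Delta_m)$ of this operator is extended to $L^2(K,\mu)$ as $g(-\Delta_m)\Pi_m$. We write $P^m_t=e^{t\Delta_m}$, we let $p^m_t$ be its kernel with respect to $\mu$, and we put
\[
\bar p^{\,m}_t(x,y)=\EE\,p^m_t(x,y).
\]

\begin{prop}\label{prop:HK}
For all $m$ and all $\omega$, the kernel $p^m_t$ satisfies \eqref{upper} and \eqref{lower} for $\tau^{-m}\le t\le1$. For $t\le\tau^{-m}$ it satisfies \eqref{upper} with $t$ replaced by $\tau^{-m}$ on the right hand side.
\end{prop}

\begin{proof}
With unit conductances, the transition matrix $R$ of the discrete time walk on $V_\infty$ satisfies, by \cite{BBgraph},
\begin{equation}\label{subG}
R^k(x,y)\le Ck^{-\gamma}\exp\Big(-c\big(|x-y|^{d_w}/k\big)^{1/(d_w-1)}\Big),\qquad k\ge1 .
\end{equation}
The reverse inequality holds, with other constants, for $R^k+R^{k+1}$ when $k$ is at least the graph distance, which is comparable to $|x-y|$. These estimates are stable under bounded changes of the conductances and under rough isometries, with uniform constants \cite{BB04,HK}; see \cite[Section 2.1]{DKN} for the statements.

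Let $Lf(x)=\sum_{y\sim x}\omega_{xy}(f(y)-f(x))$ on $V_\infty$ and $\kappa=4d\Lambda$. Take two copies of $(V_\infty,\omega)$ and join the two copies of $x$ by an edge of conductance $\kappa-\sum_{y\sim x}\omega_{xy}\in[\kappa/2,\kappa]$. This graph is roughly isometric to $V_\infty$, and its walk projects to the chain with matrix $I+L/\kappa$. That matrix therefore satisfies the same estimates. We now average over a Poisson number of steps of mean $\kappa t$, and use that $k$ steps cover a distance at most $k$. For the matrix $p^\infty_t=e^{tL}$ this gives
\[
p^\infty_t(x,y)\le C(t\vee1)^{-\gamma}\exp\big(-c|x-y|/(t\vee1)^{1/d_w}\big),\qquad t>0,
\]
and $p^\infty_t(x,y)\ge ct^{-\gamma}$ when $t\ge1$ and $|x-y|\le2d\,t^{1/d_w}$. These bounds hold for every choice of conductances in $[\Lambda^{-1},\Lambda]$.

The graph $V_\infty$ is a union of translates of $\ell^mV_m$, which we call blocks. The folding map $\varphi$ onto $[0,\ell^m]^d$ sends each block isomorphically onto $\ell^mV_m$, and the two ends of an edge between two blocks have the same image. Pull back the conductances of $V_m$ to all blocks by $\varphi$, and give conductance $1$ to the other edges. Then $\varphi$ maps the walk on $V_\infty$ to the walk on $\ell^mV_m$, so that for $x,y\in V_m$
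\[
p^m_t(x,y)=N^m\sum_{z\in\varphi^{-1}(\ell^my)}p^\infty_{\tau^mt}(\ell^mx,z).
\]
The lower bound follows by keeping the term $z=\ell^my$. For the upper bound, note that each block contains one such $z$, that $|\ell^mx-z|\ge\ell^m|x-y|$, and that $(\tau^mt)^{1/d_w}\le\ell^m$. Finally $\tau^\gamma=N$, and replacing centers of cubes by points of $K^\circ$ changes $|x-y|$ by at most $\sqrt d\,\ell^{-m}$.
\end{proof}

By the semigroup property, the proposition also gives $p_t^m\le C(t\wedge1)^{-\gamma}$ for all $t>0$.

\subsection{Fractional Gaussian Fields}

Let $W$ be a white noise on $L^2(K,\mu)$, independent of $\omega$. Expectation with respect to $W$ is denoted by $\mathbf E$. Our operators annihilate constants, so we add a mass to them.

\begin{defn}[FGF]
Let $s\ge0$ and $a>0$. The discrete and continuous fractional Gaussian fields are
\[
X^m_s(f)=W\big((1-\Delta_m)^{-s}f\big),\qquad X_s(f)=W\big((1-a\Delta)^{-s}f\big),\qquad f\in L^2(K,\mu).
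\]
\end{defn}

As in \cite{BC}, for $s>0$ the operator $(1-\Delta_m)^{-s}$ has the kernel
\begin{equation}\label{riesz}
G^m_s(x,y)=\frac1{\Gamma(s)}\int_0^{\infty}t^{s-1}e^{-t}p^m_t(x,y)\,dt,
\end{equation}
and $G^m_{2s}$ is the covariance of $X^m_s$. The case $s=1/2$ is the free field. Allowing any mass $\lambda>0$, its variance in the direction $f$ is
\begin{equation}\label{laplace}
Z_m(\omega)=\langle f,(\lambda-\Delta_m)^{-1}f\rangle=\int_0^\infty e^{-\lambda t}\langle f,P^m_tf\rangle\,dt .
\end{equation}
This quantity has the variational expression
\begin{equation}\label{primal}
Z_m(\omega)=\max_{v:V_m\to\R}\big\{2\langle f,v\rangle-\lambda\|v\|_2^2-\E_m(v)\big\}.
\end{equation}
The maximum is attained at $u=(\lambda-\Delta_m)^{-1}f$, and
\begin{equation}\label{energy}
\E_m(u)\le\langle f,u\rangle\le\lambda^{-1}\|f\|_2^2 .
\end{equation}

\section{Regularity properties and self-averaging}

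\subsection{H\"older regularity of the discrete heat kernels}

Such estimates are usually derived from the parabolic Harnack inequality. We give a direct coupling proof.

\begin{lem}\label{lem:holder}
There is $\theta\in(0,1)$ such that for all $m$, all $\omega$, all $x,y\in V_m$ and all $t>0$,
\[
\|p^m_t(x,\cdot)-p^m_t(y,\cdot)\|_{1}\le4\left(\frac{|x-y|}{(t\wedge1)^{1/d_w}}\right)^{\theta}.
\]
\end{lem}

\begin{proof}
Call the left hand side $\delta_t(x,y)$. It is at most $2$ and is non-increasing in $t$, so we may assume $t\le1$. Let $H$ be the supremum of $\delta_t(x,y)\,(t^{1/d_w}/|x-y|)^\theta$ over $0<t\le1$ and $x\ne y$. It is finite because $V_m$ is finite.

Fix $t,x,y$ and put $r=|x-y|\ge\ell^{-m}$. If $r^{d_w}>t/2$, the quantity in the supremum is at most $4$. Otherwise let $t'=r^{d_w}\in[\tau^{-m},t/2]$. By \eqref{lower}, both $p^m_{t'}(x,\cdot)$ and $p^m_{t'}(y,\cdot)$ are at least $cr^{-d_h}$ on the cubes within distance $r$ of $x$. Hence there are random vertices $\xi,\xi'$ with these densities which coincide with probability at least some $c_1>0$. By \eqref{upper}, the mean of $|\xi-\xi'|$ is at most $C_1r$. By H\"older's inequality, the mean of $|\xi-\xi'|^\theta$ is at most $(C_1r)^\theta(1-c_1)^{1-\theta}$. The Markov property bounds $\delta_t(x,y)$ by the mean of $\delta_{t-t'}(\xi,\xi')$, whence
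\[
\delta_t(x,y)\le H\,(2C_1)^\theta(1-c_1)^{1-\theta}\big(r/t^{1/d_w}\big)^\theta .
\]
For small $\theta$ the number $(2C_1)^\theta(1-c_1)^{1-\theta}$ is less than $1$, and then $H\le4$.
\end{proof}

We say that a sequence of kernels \emph{converges} if it converges uniformly on $[T_1,T_2]\times K^\circ\times K^\circ$ for all $0<T_1<T_2<\infty$.

\begin{cor}\label{cor:compact}
For every $\omega$, any subsequence of $(p^m)$ has a further subsequence which converges to a continuous function on $(0,\infty)\times K\times K$. The same holds for $(\bar p^{\,m})$.
\end{cor}

\begin{proof}
For $t\ge T_1$ the kernels are uniformly bounded. Writing $P^m_t=P^m_{t/2}P^m_{t/2}$ and using Lemma \ref{lem:holder}, we get for $x,x',y\in K^\circ$
\[
|p^m_t(x,y)-p^m_t(x',y)|\le C(T_1)\,(|x-x'|+\ell^{-m})^\theta .
\]
The spectral theorem gives $|\partial_tp^m_t(x,y)|\le Ct^{-1}\max_zp^m_{t/2}(z,z)$. These bounds do not depend on $\omega$ and the kernels are symmetric. The Arzel\`a--Ascoli argument therefore applies to both sequences.
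\end{proof}

\subsection{Self-averaging of the covariance}

Since $\rho^{-m}=(\ell^{-m})^{d_w-d_h}$, the following lemma is the analogue of \cite[Lemma 2.1]{BC} for two neighboring vertices.

\begin{lem}\label{lem:current}
For every function $u$ on $V_m$ and every edge $e$,
\[
\omega_e|\nabla_eu|\le\rho^{-m}\|\Delta_mu\|_1 .
\]
\end{lem}

\begin{proof}
Let $e=\{x,y\}$ with $u(x)>u(y)$, and let $A=\{u\ge u(x)\}$. Then
\[
\int_A(-\Delta_mu)\,d\mu=\rho^m\sum_{z\in A,\ z'\notin A,\ z\sim z'}\omega_{zz'}(u(z)-u(z')).
\]
All terms of the sum are positive, and one of them is $\omega_e|\nabla_eu|$.
\end{proof}

\begin{prop}\label{prop:var}
For $\lambda>0$ and $f\in L^\infty(K,\mu)$,
\[
\Var Z_m\le C(\lambda)\,\ell^{-m\theta}\|f\|_\infty^4 .
\]
\end{prop}

\begin{proof}
Assume $\|f\|_\infty=1$ and let $u=(\lambda-\Delta_m)^{-1}f$. Integrating Lemma \ref{lem:holder} against $e^{-\lambda t}dt$ gives $|\nabla_eu|\le C(\lambda)\ell^{-m\theta}$. Since $\|\Delta_mu\|_\infty=\|\lambda u-\Pi_mf\|_\infty\le2$, Lemma \ref{lem:current} gives $\rho^m|\nabla_eu|\le2\Lambda$. Multiplying these two bounds, we obtain
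\[
\max_e\rho^m(\nabla_eu)^2\le C(\lambda)\ell^{-m\theta}.
\]
Let $\omega^{(e)}$ be obtained from $\omega$ by resampling $\omega_e$. Using $u$ as a test function in \eqref{primal} for $\omega^{(e)}$, we find
\[
Z_m(\omega)-Z_m(\omega^{(e)})\le\Lambda\rho^m(\nabla_eu)^2 .
\]
The Efron--Stein inequality \cite[Theorem 3.1]{BLM} now yields
\[
\Var Z_m\le\sum_e\EE\big(Z_m(\omega)-Z_m(\omega^{(e)})\big)_+^2\le C(\lambda)\ell^{-m\theta}\,\EE\,\E_m(u),
\]
and we conclude by \eqref{energy}.
\end{proof}

\begin{cor}\label{cor:self}
Almost surely, $p^m-\bar p^{\,m}$ converges to $0$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:var} and the Borel--Cantelli lemma, almost surely $Z_m-\EE Z_m\to0$ for all integers $\lambda\ge1$ and all $f$ in a countable dense subset of $C(K)$. Fix such an $\omega$. Let $r$ be a limit point of $p^m-\bar p^{\,m}$, and denote also by $r_t$ the operator with kernel $r_t$. By \eqref{laplace} and dominated convergence, the Laplace transform of the bounded continuous function $t\mapsto\langle f,r_tf\rangle$ vanishes at all positive integers. Thus $\langle f,r_tf\rangle=0$ for all $t$ and for a dense set of $f$. As $r_t$ is symmetric and continuous, $r=0$. The claim follows from Corollary \ref{cor:compact}.
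\end{proof}

\section{Convergence of the discrete heat kernels}

\subsection{Preliminary lemmas}

For $f\in L^2(K,\mu)$, $r>0$ and a Borel set $A\subset K$, put
\[
I_r(f,A)=r^{-d_h-d_w}\int_A\int_{|y-x|\le r}(f(x)-f(y))^2d\mu(y)d\mu(x),\qquad \|f\|_*^2=\sup_{r>0}I_r(f,K).
\]
The first two lemmas follow the Besov description of the domain of a Dirichlet form in \cite{GHL}.

\begin{lem}\label{lem:besov}
Let $t>0$, $r=t^{1/d_w}$ and $0\le w(x,y)\le t^{-\gamma}e^{-c_0|x-y|/r}$. Then
\[
\frac1t\int_A\int_K(f(x)-f(y))^2w(x,y)\,d\mu(y)d\mu(x)\le C(c_0)\sum_{j\ge0}2^{-j}I_{2^jr}(f,A).
\]
\end{lem}

\begin{proof}
We have $t^{-1-\gamma}=r^{-d_h-d_w}$. The pairs with $|x-y|\le r$ contribute at most $I_r(f,A)$. For $j\ge1$, those with $2^{j-1}r<|x-y|\le2^jr$ contribute at most $e^{-c_02^{j-1}}2^{j(d_h+d_w)}I_{2^jr}(f,A)$.
\end{proof}

We call $q$ \emph{admissible} if it is the continuous symmetric kernel of a conservative Markov semigroup on $L^2(K,\mu)$ and satisfies \eqref{upper} and \eqref{lower}. By \eqref{upper}, such a semigroup is strongly continuous. Consider the measures
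\[
\nu^q_{f,t}(A)=\frac1{2t}\int_A\int_K(f(x)-f(y))^2q_t(x,y)\,d\mu(y)d\mu(x).
\]
As $t\downarrow0$, the mass $\nu^q_{f,t}(K)$ increases to the Dirichlet form $\Q(f)\in[0,\infty]$ of $q$. If $\Q$ is regular and $\Q(f)<\infty$, then $\nu^q_{f,t}$ converges weakly to the energy measure $\nu^q_f$ of $f$, normalized so that $\nu^q_f(K)=\Q(f)$; see \cite[Section 3.2]{FOT}.

\begin{lem}\label{lem:forms}
Let $q$ be admissible. Then $\Q(f)$, $\E(f)$ and $\|f\|_*^2$ are comparable on $L^2(K,\mu)$. The form $\Q$ has domain $\F$ and is nonzero, local, regular and conservative. For $f\in\F$, the measure $\nu^q_f$ gives no mass to the boundary of any cube $Q\in V_k$, $k\ge0$.
\end{lem}

\begin{proof}
Lemma \ref{lem:besov} gives $\Q(f)\le C\|f\|_*^2$. By \eqref{lower},
\begin{equation}\label{Ilow}
I_r(f,A)\le C\nu^q_{f,r^{d_w}}(A),\qquad r\le1,
\end{equation}
and $I_r(f,K)\le C\nu^q_{f,1}(K)$ for $r\ge1$. Thus $\|f\|_*^2\le C\Q(f)$. The same applies to $q=p$, so $\Q$ is comparable to $\E$. In particular $\Q$ is regular with domain $\F$. It is local because $q_t(x,y)=o(t)$ uniformly away from the diagonal.

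Let $A$ be closed and let $A_\delta$ be its open $\delta$-neighborhood. We use in turn weak convergence, Lemma \ref{lem:besov} with the domination $I_r\le\|f\|_*^2$, and \eqref{Ilow} for $p$:
\[
\nu^q_f(A)\le\liminf_{t\to0}\nu^q_{f,t}(A_\delta)\le C\limsup_{r\to0}I_r(f,A_\delta)\le C\limsup_{t\to0}\nu^p_{f,t}(A_\delta)\le C\nu^p_f(\overline{A_\delta}).
\]
Letting $\delta\to0$ gives $\nu^q_f(A)\le C\nu^p_f(A)$. The last claim then follows from item 3 of Theorem \ref{thm:known}.
\end{proof}

The next lemma says that the averaged kernel only sees the local shape of the carpet.

\begin{lem}\label{lem:local}
Let $0\le h\le k\le m$, and let $O$ be an open cube whose closure is a union of cubes of level $k$. Let $\Psi$ be a similarity of ratio $\ell^h$ which maps the cubes of $V_k$ contained in $\overline O$ onto the cubes of $V_{k-h}$ contained in $\Psi(\overline O)$. For $x,y\in K^\circ\cap O$ and $\tau^{-m}\le t\le\tau^{-h}$,
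\[
\big|\bar p^{\,m}_t(x,y)-N^h\,\bar p^{\,m-h}_{\tau^ht}(\Psi x,\Psi y)\big|\le Ct^{-\gamma}\exp\big(-c\,\dist(y,O^c)/t^{1/d_w}\big).
\]
The same inequality holds for $0<t\le\tau^{-h}$ if both averaged kernels are replaced by $p$.
\end{lem}

\begin{proof}
Put $r=t^{1/d_w}$ and $\delta=\dist(y,O^c)$. If $\delta\le4dr$ the claim follows from \eqref{upper}, so assume $\delta>4dr$. Let $p^{m,O}_t$ be the kernel of the walk killed on the set $D$ of cubes of $V_m$ which meet $\partial O$. These cubes are at distance at least $\delta/2$ from $y$. By the strong Markov property and Proposition \ref{prop:HK},
\begin{equation}\label{kill}
0\le p^m_t(x,y)-p^{m,O}_t(x,y)\le\sup_{t'\le t,\ z\in D}p^m_{t'}(z,y)\le C\delta^{-d_h}e^{-c\delta/r}\le Ct^{-\gamma}e^{-c\delta/r}.
\end{equation}
The same bound holds for $N^hp^{m-h}_{\tau^ht}(\Psi x,\Psi y)$ and the walk killed at $\partial\Psi(O)$. The killed walk only uses edges between cubes contained in $\overline O$, and $\Psi$ is an isomorphism from the subgraph of $V_m$ in $\overline O$ to the subgraph of $V_{m-h}$ in $\Psi(\overline O)$. The conductances being i.i.d., $p^{m,O}_t(x,y)$ and $N^hp^{m-h,\Psi(O)}_{\tau^ht}(\Psi x,\Psi y)$ have the same law. Taking expectations proves the first claim.

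For the second claim, let $f$ have compact support in $K\cap\Psi(O)$, and extend $f\circ\Psi$ by $0$ outside $O$. For small $r'$ we have $I_{r'}(f\circ\Psi,K)=\rho^hI_{\ell^hr'}(f,K)$. By Lemma \ref{lem:forms}, $f\circ\Psi\in\F$ if and only if $f\in\F$. Item 1 of Theorem \ref{thm:known}, used at levels $k$ and $k-h$, and the invariance of $\E$ under the isometries of $[0,1]^d$ give $\E(f\circ\Psi)=\rho^h\E(f)$. Also $\|f\circ\Psi\|_2^2=N^{-h}\|f\|_2^2$. The parts of $\E$ on $O$ and on $\Psi(O)$ thus correspond under $\Psi$, and the kernels of the killed diffusions satisfy $p^O_t(x,y)=N^hp^{\Psi(O)}_{\tau^ht}(\Psi x,\Psi y)$ almost everywhere. The bound \eqref{kill} holds for $p$ with $D=K\cap\partial O$, and the claim follows by continuity of $p$.
\end{proof}

\subsection{Identification of the limit points}

\begin{prop}\label{prop:ident}
Every limit point $q$ of $(\bar p^{\,m})$ has the form $q_t=p_{at}$ for some $a\in(0,\infty)$.
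\end{prop}

\begin{proof}
By Corollary \ref{cor:self}, $q$ is also a limit point of $(p^m)$ for almost every $\omega$. Symmetry, conservation of mass, the semigroup property and the bounds of Proposition \ref{prop:HK} pass to the limit, so $q$ is admissible. By Lemma \ref{lem:forms} and the uniqueness in Theorem \ref{thm:known}, it suffices to show that its form $\Q$ is invariant. The requirements of Definition \ref{def:inv} on the domain hold because $\Q$ and $\E$ have the same domain.

Let $\Psi$ be an isometry mapping a cell $S$ of level $k$ onto a cell $S'$ of level $k$. We claim that for $f,g\in\F$,
\begin{equation}\label{isom}
f=g\circ\Psi\ \text{ on }S\quad\Longrightarrow\quad\nu^q_f(S)=\nu^q_g(S').
\end{equation}
Let $O$ be the interior of the cube which is the convex hull of $S$, and let $\psi$ be continuous with compact support in $O$. Pass to the limit in Lemma \ref{lem:local} with $h=0$ and use the symmetry of $q_t$. This shows that
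\[
|q_t(x,y)-q_t(\Psi x,\Psi y)|=o(t)\qquad\text{as }t\to0,
\]
uniformly for $x\in K\cap\operatorname{supp}\psi$ and $y\in K\cap O$. For such $x$, the bound \eqref{upper} gives $q_t(x,y)=o(t)$ uniformly for $y\notin O$, and $q_t(\Psi x,y)=o(t)$ uniformly for $y\notin\Psi(O)$. Since $f,g\in L^2(K,\mu)$ and $\Psi$ maps $\mu|_S$ to $\mu|_{S'}$, it follows that
\[
\int\psi\,d\nu^q_{f,t}-\int\psi\circ\Psi^{-1}\,d\nu^q_{g,t}\longrightarrow0 .
\]
Therefore $\nu^q_f(O)=\nu^q_g(\Psi(O))$. Boundaries of cubes carry no energy by Lemma \ref{lem:forms}, so \eqref{isom} holds.

For the same reason $\Q(f)=\sum_S\nu^q_f(S)$, the sum being over the cells of level $k$. Apply this identity to $f\circ\varphi_S$. On each cell $\varphi_S$ is an isometry onto $S$, so \eqref{isom} gives $\Q(f\circ\varphi_S)=N^k\nu^q_f(S)$. In other words,
\[
\Q^S(f|_S)=\nu^q_f(S),\qquad f\in\F .
\]
This proves (a). Property (b) follows by applying \eqref{isom} to the functions $g\circ\Psi\circ\varphi_S$ and $g\circ\varphi_{S'}$, which both belong to $\F$.
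\end{proof}

\subsection{Convergence of the whole sequence}

It remains to exclude that the constant $a$ depends on the subsequence. We show that a good approximation at one level bounds the speed at all higher levels, with an error that does not accumulate.

\begin{prop}\label{prop:unique}
If $(p_{at})_{t>0}$ and $(p_{bt})_{t>0}$ are both limit points of $(\bar p^{\,m})$, then $a=b$.
\end{prop}

\begin{proof}
By symmetry it is enough to prove $b\le a$. In this proof the constants may depend on $a$.

The \emph{pattern} at level $k$ of a point $v\in\ell^{-k}\Z^d$ records which of the $2^d$ cubes of level $k$ containing $v$ belong to $V_k$. The corner subcubes of a retained cube are always retained, so $v$ has the same pattern at all higher levels. There are finitely many patterns. Hence there is $k_0$ such that every pattern which occurs at some level occurs at level $k_0$.

Fix $n\ge k_0$ and $\sigma$ with $\tau^{-n}\le\sigma\le\min(1,1/a)$. For $m\ge n$ put
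\[
h=m-n,\qquad k=k_0+h,\qquad t=\sigma\tau^{-h}.
\]
We claim that on $K^\circ\times K^\circ$
\begin{equation}\label{meso}
t^\gamma\,|\bar p^{\,m}_t-p_{at}|\le\eta:=\sigma^\gamma\,\|\bar p^{\,n}_\sigma-p_{a\sigma}\|_\infty+C\exp(-c\,\sigma^{-1/d_w}).
\end{equation}
Note that $\eta$ does not depend on $m$. Given $y\in K^\circ$, choose $v\in\ell^{-k}\Z^d$ with $|y-v|_\infty\le\ell^{-k}/2$, and let $O=v+(-\ell^{-k},\ell^{-k})^d$. Then
\[
\dist(y,O^c)/t^{1/d_w}\ge\tfrac12\,\ell^{-k_0}\sigma^{-1/d_w}.
\]
If $x\notin O$, then \eqref{meso} at $(x,y)$ follows from \eqref{upper} for each of the two kernels. If $x\in O$, choose $v'\in\ell^{-k_0}\Z^d$ whose pattern at level $k_0$ is that of $v$ at level $k$, and let $\Psi(z)=v'+\ell^h(z-v)$. Apply Lemma \ref{lem:local} to $\bar p^{\,m}$ at time $t$ and to $p$ at time $at$. Since $t^\gamma N^h=\sigma^\gamma$, this gives \eqref{meso}.

Taking the geometric mean of \eqref{meso} and \eqref{upper}, we get
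\[
|\bar p^{\,m}_t(x,y)-p_{at}(x,y)|\le C\sqrt\eta\;t^{-\gamma}\exp\big(-c|x-y|/t^{1/d_w}\big).
\]
Let $f\in\F$ be non-constant. Lemmas \ref{lem:besov} and \ref{lem:forms} now yield
\begin{align}
\frac1t\,\EE\langle f,f-P^m_tf\rangle&=\frac1{2t}\iint(f(x)-f(y))^2\,\bar p^{\,m}_t(x,y)\,d\mu(x)d\mu(y)\nonumber\\
&\le\frac1t\langle f,f-P_{at}f\rangle+C\sqrt\eta\,\|f\|_*^2\le(a+C\sqrt\eta)\,\E(f).\label{onestep}
\end{align}

For every $\omega$, the function $T\mapsto T^{-1}\langle f,f-P^m_Tf\rangle$ is non-increasing. Indeed, by the spectral theorem it is a combination with nonnegative coefficients of the functions $(1-e^{-\lambda T})/T$, $\lambda\ge0$, and $1/T$, the last one coming from $f-\Pi_mf$. Fix $T>0$. For large $m$ we have $t\le T$, and therefore
\[
\frac1T\,\EE\langle f,f-P^m_Tf\rangle\le(a+C\sqrt\eta)\,\E(f).
\]
Let $m\to\infty$ along a subsequence on which $\bar p^{\,m}_T\to p_{bT}$, and then let $T\to0$. The left hand side tends to $b\,\E(f)$, so $b\le a+C\sqrt\eta$. Finally let $n\to\infty$ along a subsequence on which $\bar p^{\,n}_\sigma\to p_{a\sigma}$, and then let $\sigma\to0$. This sends $\eta$ to $0$ and gives $b\le a$.
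\end{proof}

We can now prove the homogenization theorem. Let $Y^m$ be the continuous time walk on $V_m$ with generator $\Delta_m$.

\begin{thm}\label{thm:main}
Let $K$ be a generalized Sierpinski carpet and assume \eqref{A}. There is a constant $a\in(0,\infty)$, depending only on $K$ and on the law of $\omega_e$, such that the following holds for almost every $\omega$.
\begin{enumerate}
\item For all $0<T_1<T_2<\infty$,
\[
\lim_{m\to\infty}\ \sup_{T_1\le t\le T_2}\ \sup_{x,y\in K^\circ}|p^m_t(x,y)-p_{at}(x,y)|=0 .
\]
\item If $x_m\in V_m$ tends to $x\in K$, then $Y^m$ started at $x_m$ converges in law, in the Skorokhod topology, to $(B_{at})_{t\ge0}$ started at $x$.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary \ref{cor:compact} and Propositions \ref{prop:ident} and \ref{prop:unique}, $\bar p^{\,m}$ converges to $(p_{at})_{t>0}$ for a single constant $a$. Corollary \ref{cor:self} then gives item 1, which implies the convergence of the finite dimensional distributions in item 2. By Proposition \ref{prop:HK}, for $t\le\varepsilon\le1$ and any starting point, the probability that $|Y^m_t-Y^m_0|>\delta$ is at most $C\exp(-c\delta/(\varepsilon\vee\tau^{-m})^{1/d_w})$. Tightness follows from the strong Markov property and Aldous' criterion.
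\end{proof}

\begin{remark}
For constant conductances, Theorem \ref{thm:main} is a counterpart for the graphs $V_m$ of the result of \cite{CC} on Euclidean domains. We denote by $a_*$ the constant obtained for $\omega\equiv1$.
\end{remark}

\section{Convergence of the discrete fields}

\subsection{Conductances with finite first moments}

In this subsection we only assume \eqref{B}. For $M\ge1$ let $\omega^M_e=(\omega_e\wedge M)\vee M^{-1}$. The point of the next lemma is that the cost of this truncation is small uniformly in $m$.

We need the dual of \eqref{primal}. For a function $J$ on the edges, define the function $\nabla^*J$ on $V_m$ by $\langle\nabla^*J,v\rangle=\rho^m\sum_eJ_e\nabla_ev$. Then
\begin{equation}\label{dual}
Z_m(\omega)=\min_J\Big\{\rho^m\sum_e\frac{J_e^2}{\omega_e}+\frac1\lambda\|\Pi_mf-\nabla^*J\|_2^2\Big\}.
\end{equation}
Indeed, write $2\langle f,v\rangle=2\langle\Pi_mf-\nabla^*J,v\rangle+2\rho^m\sum_eJ_e\nabla_ev$ and complete the squares. This bounds each expression in \eqref{primal} by each expression in \eqref{dual}, with equality for $v=u$ and $J_e=\omega_e\nabla_eu$.

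\begin{lem}\label{lem:trunc}
For all $m$, all $\lambda>0$ and all $f\in L^2(K,\mu)$,
\[
\EE|Z_m(\omega)-Z_m(\omega^M)|\le\frac{\varepsilon_M}{\lambda}\|f\|_2^2,\qquad\text{where}\quad
\varepsilon_M=\frac{\EE(\omega_e-M)_+}{\EE[\omega^M_e]}+\frac{\EE(\omega_e^{-1}-M)_+}{\EE[1/\omega^M_e]} .
\]
Moreover $\varepsilon_M\to0$ as $M\to\infty$.
\end{lem}

\begin{proof}
Let $u$ and $J_e=\omega^M_e\nabla_eu$ be the optimizers for $\omega^M$. Using them in \eqref{primal} and \eqref{dual} for $\omega$ gives
\begin{equation}\label{sandwich}
-\rho^m\sum_e(\omega_e-M)_+(\nabla_eu)^2\le Z_m(\omega)-Z_m(\omega^M)\le\rho^m\sum_e(\omega_e^{-1}-M)_+J_e^2 .
\end{equation}
Fix $e$ and freeze the other conductances. The operator $\lambda-\Delta_m$ depends on the conductance $z=\omega^M_e$ through a nonnegative perturbation of rank one. By the Sherman--Morrison formula, $\nabla_eu=\beta/(1+zR)$, where $\beta\in\R$ and $R\ge0$ do not depend on $z$. Thus $(\nabla_eu)^2$ is smallest when $z=M$, and $J_e^2$ is smallest when $z=M^{-1}$. These are precisely the values of $z$ on the events $\{\omega_e>M\}$ and $\{\omega_e^{-1}>M\}$ respectively. Integrating first over $\omega_e$, we obtain
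\begin{align*}
\EE\big[(\omega_e-M)_+(\nabla_eu)^2\big]&\le\frac{\EE(\omega_e-M)_+}{\EE[\omega^M_e]}\ \EE\big[\omega^M_e(\nabla_eu)^2\big],\\
\EE\big[(\omega_e^{-1}-M)_+J_e^2\big]&\le\frac{\EE(\omega_e^{-1}-M)_+}{\EE[1/\omega^M_e]}\ \EE\big[J_e^2/\omega^M_e\big].
\end{align*}
Since $J_e^2/\omega^M_e=\omega^M_e(\nabla_eu)^2$, the bound follows from \eqref{sandwich} and from \eqref{energy} for $\omega^M$. By \eqref{B}, the numerators in $\varepsilon_M$ tend to $0$ and the denominators have positive limits.
\end{proof}

\begin{thm}\label{thm:moments}
Assume \eqref{B}. There is a deterministic constant $a$, with
\[
\frac{a_*}{\EE[\omega_e^{-1}]}\le a\le a_*\,\EE[\omega_e],
\]
such that for every $f\in L^2(K,\mu)$ and every continuous function $g$ on $[0,\infty)$ vanishing at infinity,
\[
\lim_{m\to\infty}\EE\,\|g(-\Delta_m)f-g(-a\Delta)f\|_2^2=0 .
\]
Under \eqref{A}, $a$ is the constant of Theorem \ref{thm:main}, and for almost every $\omega$ we have $g(-\Delta_m)f\to g(-a\Delta)f$ for all such $f$ and $g$.
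\end{thm}

\begin{proof}
Let $a_M$ be the constant of Theorem \ref{thm:main} for $\omega^M$. By \eqref{laplace} and dominated convergence,
\begin{equation}\label{ZM}
Z_m(\omega^M)\longrightarrow\langle f,(\lambda-a_M\Delta)^{-1}f\rangle
\end{equation}
almost surely and in mean. The function $Z_m$ is convex in $(\omega_e)$ by \eqref{primal}, and concave in $(1/\omega_e)$ by \eqref{dual}. Jensen's inequality gives
\[
Z_m\big(\EE[\omega_e^M]\big)\le\EE Z_m(\omega^M)\le Z_m\big(1/\EE[1/\omega_e^M]\big),
\]
where the outer terms correspond to constant conductances. Taking $f=\Phi_1$ and $m\to\infty$, we find $a_*/\EE[1/\omega_e^M]\le a_M\le a_*\EE[\omega_e^M]$. So $(a_M)$ has a limit point $a$ in the stated interval. Combining \eqref{ZM} with Lemma \ref{lem:trunc}, we see that $Z_m(\omega)\to\langle f,(\lambda-a\Delta)^{-1}f\rangle$ in mean, for all $f$ and $\lambda$.

The functions $x\mapsto(\lambda+x)^{-1}$, $\lambda>0$, span a dense subspace of the continuous functions vanishing at infinity. By polarization and approximation,
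\[
\langle f',g(-\Delta_m)f\rangle\longrightarrow\langle f',g(-a\Delta)f\rangle
\]
in mean, for all $f,f'$ and $g$. We conclude by expanding the square $\|g(-\Delta_m)f-g(-a\Delta)f\|_2^2$ and applying this to $g$ and to $g^2$. Under \eqref{A}, the same argument applies to each $\omega$ for which item 1 of Theorem \ref{thm:main} holds.
\end{proof}

\subsection{Convergence in Sobolev spaces and uniform convergence}

From now on $X_s$ is defined with the constant $a$ of Theorem \ref{thm:moments}. For $\alpha\ge0$ we use the norm
\[
\|\psi\|^2_{H^{-\alpha}}=\sum_{j\ge0}(1+\lambda_j)^{-\alpha}\psi(\Phi_j)^2 .
\]
The discrete field is the function $X^m_s(x)=W(G^m_s(x,\cdot))$ when $s>0$. Let $G_s$ be defined by \eqref{riesz} with $p_{at}$ in place of $p^m_t$.

\begin{thm}\label{thm:fields}
\
\begin{enumerate}
\item Assume \eqref{B}, and let $s\ge0$ and $\alpha>d_h/d_w$. Then $\EE\,\mathbf E\|X^m_s-X_s\|^2_{H^{-\alpha}}\to0$. Under \eqref{A}, $\mathbf E\|X^m_s-X_s\|^2_{H^{-\alpha}}\to0$ for almost every $\omega$.
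\item Assume \eqref{A}, and let $s>\frac{d_h}{2d_w}$. Then $X_s$ is given by a continuous version of $x\mapsto W(G_s(x,\cdot))$, and for almost every $\omega$
\[
\lim_{m\to\infty}\mathbf E\sup_{x\in K^\circ}|X^m_s(x)-X_s(x)|=0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
For item 1, we have
\[
\mathbf E\|X^m_s-X_s\|^2_{H^{-\alpha}}=\sum_{j\ge0}(1+\lambda_j)^{-\alpha}\,\big\|(1-\Delta_m)^{-s}\Phi_j-(1-a\Delta)^{-s}\Phi_j\big\|_2^2 .
\]
Each squared norm on the right is at most $4$. It tends to $0$ by Theorem \ref{thm:moments} if $s>0$, and because $\Pi_m\Phi_j\to\Phi_j$ if $s=0$. We conclude by \eqref{trace} and dominated convergence.

For item 2 we follow the entropy method used in \cite[Section 3]{BC}. Fix $\omega$ as in Theorem \ref{thm:main}. We have $\|p^m_t(x,\cdot)\|_2\le C(t\wedge1)^{-\gamma/2}$, and likewise for $p_{at}$. Since $s>\gamma/2$, dominated convergence in \eqref{riesz} gives
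\[
\delta_m:=\sup_{x\in K^\circ}\|G^m_s(x,\cdot)-G_s(x,\cdot)\|_2\longrightarrow0 .
\]
Choose $0<\beta\le\theta/2$ with $s>\gamma/2+\beta/d_w$. By Lemma \ref{lem:holder} and the inequality $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$, we have for $x,y\in V_m$
\[
\|p^m_t(x,\cdot)-p^m_t(y,\cdot)\|_2\le C|x-y|^\beta\,(t\wedge1)^{-\gamma/2-\beta/d_w}.
\]
Integrating in $t$ yields $\|G^m_s(x,\cdot)-G^m_s(y,\cdot)\|_2\le C(s)|x-y|^\beta$. This bound passes to $G_s$, so $W(G_s(x,\cdot))$ has a continuous version. By Fubini's theorem it represents $X_s$.

The Gaussian field $D_m=X^m_s-X_s$ has standard deviation at most $\delta_m$ at every point of $K^\circ$. In its canonical metric, each of the $N^j$ sets $K^\circ\cap Q$, $Q\in V_j$, has diameter at most $C(s)\ell^{-j\beta}$. This is true also for $j>m$, since $X^m_s$ is then constant on $K^\circ\cap Q$. Dudley's bound \cite[Theorem 1.3.3]{AT} gives
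\[
\mathbf E\sup_{K^\circ}|D_m|\le\delta_m+C(s)\int_0^{2\delta_m}\sqrt{\ln(2+1/u)}\,du ,
\]
and the right hand side tends to $0$.
\end{proof}

\begin{remark}
The standard planar carpet has $d_h<d_w$ \cite{BB99}, so item 2 applies to $s=1/2$. Under \eqref{A}, the massive free field in almost every environment thus converges uniformly to that of the carpet, and its maximum converges in law.
\end{remark}

\end{document}
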